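\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\Vol}{\mathrm{Vol}}

\title{Ultrasparsifiers for Minkowski Sums and Sums of Seminorms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Recent work shows that every sum of seminorms on $\R^n$ has a sparsifier with $O(n)$ terms, where the hidden constant is large and unspecified. Some sums need $n$ terms for any finite approximation. We show that this trivial bound can be approached: for every $\delta>0$, there is a sparsifier with at most $(1+\delta)n$ terms whose approximation factor depends only on $\delta$.

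For $\ell_1$ norms the factor is $O(1/\delta^2)$. Hence every $n$-dimensional subspace of $L_1$ embeds into $\ell_1^{(1+\delta)n}$ with distortion polynomial in $1/\delta$. This extends Kashin's theorem from Euclidean space to all subspaces of $L_1$. Even for $\ell_p^n$ with $1<p<2$, the earlier dimension-free bounds known to us are exponential in $1/\delta$. For arbitrary seminorms, Minkowski sums and hypergraph cuts, the factor is $\exp(O(\log^2(2/\delta)))$.

The proofs avoid discrepancy theory and apply to general convex cones. In particular, sums in any cone with a $\nu$-logarithmically homogeneous self-concordant barrier have $(1\pm\eps)$ sparsifiers with $O(\nu/\eps^2)$ terms, improving the $O(\nu^2/\eps^2)$ bound of Saunderson.
\end{abstract}

\section{Introduction}

A sparsifier replaces a long sum of nonnegative functions by a short reweighted sub-sum that is comparable to it at every input. Bencz\'ur and Karger \cite{BK96} constructed sparsifiers for graph cuts, and Talagrand \cite{Tal90} constructed them for $\ell_1$ norms. Both use $O_\eps(n\log n)$ terms in dimension $n$. Batson, Spielman, and Srivastava \cite{BSS12} removed the logarithm for quadratic forms. This year, Reis and Rothvoss \cite{RR26} removed it for $\ell_1$ norms. Basu, Brakensiek, Chen, Putterman, Reis, and Zhang \cite{BBC26} then removed it for all sums of seminorms, or equivalently for Minkowski sums of symmetric convex sets. This improved earlier bounds for hypergraphs \cite{CKN20} and for seminorms \cite{JLLS23}.

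The theorem of \cite{BSS12} says more than ``$O(n/\eps^2)$ terms suffice''. It gives $dn$ terms and approximation factor $\big(\frac{\sqrt d+1}{\sqrt d-1}\big)^2$ for \emph{every} $d>1$, so the size can be pushed all the way down to the dimension. Sparsifiers of this size are called \emph{ultrasparsifiers} \cite{ST04,KMST10}. The partial coloring arguments of \cite{RR26,BBC26} apply only while the number of terms is a large multiple of $n$.

For $\ell_1$ norms, the range $d\to1$ is a classical topic in Banach space theory. Kashin \cite{Kas77} proved that $\ell_2^n$ embeds into $\ell_1^{(1+\delta)n}$ with distortion depending only on $\delta$, and Garnaev and Gluskin \cite{GG84} showed that this dependence is polynomial. Naor and Zvavitch \cite{NZ01} obtained a polylogarithmic distortion for $\ell_p^n$ with $1<p<2$. Johnson and Schechtman \cite{JS03} obtained a distortion depending only on $p$ and $\delta$ for all subspaces of $L_p$ with $1<p<2$. Friedland and Gu\'edon \cite{FG11} gave a random embedding of $\ell_p^n$ with distortion $c(p)^{1/\delta}$. Each of these spaces is a subspace of $L_1$. In this work we treat all subspaces of $L_1$ at once, and we extend the range $d>1$ to all Minkowski sums.

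\subsection{Our Results}

Our main result is an ultrasparsifier for $\ell_1$ norms with polynomial approximation factor.

\begin{theorem}[Ultrasparsifying $\ell_1$ Norms]\label{thm:l1}
Let $A\in\R^{m\times n}$ and let $1\le k\le n$ be an integer. There is a nonnegative diagonal matrix $D$ with at most $n+k$ nonzero entries such that, for every $x\in\R^n$,
\[
\|Ax\|_1\le\|DAx\|_1\le 1600\,(n/k)^2\,\|Ax\|_1 .
\]
\end{theorem}

Geometrically, every zonotope in $\R^n$ is approximated within a factor $O((n/k)^2)$ by a zonotope with $n+k$ generators. A polynomial loss is necessary: we show in Section~\ref{sec:lower} that the factor can be $\Omega(n/k)$.

\paragraph{Embedding Subspaces of $L_1$}
Theorem~\ref{thm:l1} gives the following form of Kashin's theorem.

\begin{corollary}\label{cor:L1}
For $1\le k\le n$, every $n$-dimensional subspace of $L_1$ embeds linearly into $\ell_1^{n+k}$ with distortion at most $1600(n/k)^2$. In particular, this holds for $\ell_p^n$ and for every $n$-dimensional subspace of $L_p$, uniformly over $1\le p\le2$.
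\end{corollary}

\paragraph{Sparsifying Minkowski Sums}
To state the general bounds, define for integers $N>n\geq1$
\begin{equation}\label{eq:kappa}
\kappa(n,N)=
\begin{cases}
1+\dfrac{5}{\sqrt{N/n}-3.2}&\text{if }N\ge16n,\\[3mm]
3\,(100n/k)^{2\log_2(70n/k)}&\text{otherwise, where }k=\min\{N-n,\,n\}.
\end{cases}
\end{equation}
Thus $\kappa(n,N)\le\exp(O(\log^2(2/\delta)))$ when $N=(1+\delta)n$ with $\delta\le1$. For $0<\eps<1$ and $N=\lceil36n/\eps^2\rceil$ we have $\kappa(n,N)\le1+2\eps\le\frac{1+\eps}{1-\eps}$. For large $d=N/n$ the bound is $1+(5+o(1))/\sqrt d$, compared with $1+(4+o(1))/\sqrt d$ in \cite{BSS12}.

\begin{theorem}[Sparsifying Minkowski Sums at Every Size]\label{thm:mink}
Let $C_1,\dots,C_m$ be nonempty compact convex sets whose sum $C$ has dimension $n\ge1$, and let $N>n$. There are weights $\lambda_1,\dots,\lambda_m\ge0$, at most $N$ of them nonzero, and vectors $y,z$ such that
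\[
C+y\subseteq\sum_{i=1}^m\lambda_iC_i\subseteq\kappa(n,N)\,C+z .
\]
If every $C_i$ is symmetric about the origin, one can take $y=z=0$.
\end{theorem}

\begin{corollary}\label{cor:semi}
Let $f_1,\dots,f_m$ be seminorms on $\R^n$ and let $N>n$. There are weights $\lambda_i\ge0$, at most $N$ of them nonzero, with
\[
\sum_if_i\le\sum_i\lambda_if_i\le\kappa(n,N)\sum_if_i.
\]
In particular, every weighted hypergraph on $n$ vertices has a reweighted sub-hypergraph with at most $N$ hyperedges that preserves all cuts within a factor $\kappa(n,N)$.
\end{corollary}

\paragraph{Sparsifying Sums in Convex Cones}
Saunderson \cite{Sau25} studied sparsification in the order $\preceq_K$ of a convex cone $K$ that has a $\nu$-logarithmically homogeneous self-concordant barrier. He obtained $O(\nu^2/\eps^2)$ terms in general, and $O(\nu/\eps^2)$ terms under an extra condition on the barrier that holds for hyperbolicity cones. We show that no extra condition is needed.

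\begin{theorem}\label{thm:cone}
Let $K$ be a proper cone with a $\nu$-logarithmically homogeneous self-concordant barrier. Let $v_1,\dots,v_m\in K$ have sum $v\in\operatorname{int}K$, and let $N>\lceil\nu\rceil$. There are weights $\lambda_i\ge0$, at most $N$ of them nonzero, with
\[
v\preceq_K\sum_i\lambda_iv_i\preceq_K\kappa(\lceil\nu\rceil,N)\,v .
\]
In particular, $O(\nu/\eps^2)$ terms suffice for a $(1\pm\eps)$ approximation.
\end{theorem}

\paragraph{Scope}
Our results stop short of a tight trade-off. The optimal exponent in Theorem~\ref{thm:l1} lies between $1$ and $2$, and we do not determine it. For general seminorms we prove only a quasi-polynomial bound, and we give no efficient algorithm. For symmetric sets and $N\gg n$, Theorem~\ref{thm:mink} is the theorem of \cite{BBC26} with an explicit constant, and only the proof is new. A qualitative form of Corollary~\ref{cor:L1} may also follow by combining \cite{RR26} with the coordinate restriction methods of \cite{BKT89,JS03}. Our contribution there is the polynomial bound.

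\subsection{Technical Overview}

\paragraph{Volume as a Barrier}
Let $h_i$ be the support function of $C_i$. For a vector $w\in\R^m$ of possibly negative weights, let
\[
\Phi(w)=\Vol_n\Big\{z:\ \langle z,u\rangle\le\sum_iw_ih_i(u)\text{ for all }u\Big\}.
\]
This function comes from \cite{RR26,BBC26}, where it is shown to be convex in each variable separately. If $\Phi(\lambda-\gamma\one)>0$, then $\sum_i\lambda_iC_i$ contains a translate of $\gamma C$. Those works combine separate convexity with hypercontractivity. We use it only through the tangent line inequality
\[
\Phi(w+te_i)\ge\Phi(w)+t\,\partial_i\Phi(w),
\]
which plays the role of the rank-one update formula for determinants. A two-sided greedy procedure in the style of \cite{BSS12} then reduces the number of terms to $36n$ at a constant loss.

\paragraph{From $36n$ Terms to $n+k$ Terms}
For a set $I\subseteq[m]$, consider
\[
M(I)=\int_0^1k\gamma^{k-1}\,\Phi(\one_I-\gamma\one)\,d\gamma .
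\]
Integrating over $\gamma$ raises the degree of homogeneity from $n$ to $n+k$. Our key lemma shows that $M$ satisfies one direction of the Cauchy--Binet formula in that degree:
\[
M([m])\le\sum_{|J|=n+k}M(J).
\]
The left side equals $\Phi(\one)/\binom{n+k}{k}$. Each term on the right is at most $\gamma_J^k\,\Phi(\one_J)$, where $\gamma_J$ measures how large a multiple of $C$ fits inside $\sum_{i\in J}C_i$. For zonotopes, the sum of the volumes $\Phi(\one_J)$ is exactly $\binom{m-n}{k}\Phi(\one)$. Some $J$ therefore has $\gamma_J=\Omega(k^2/n^2)$. This averaging over subsets is in the spirit of volume sampling for matrices \cite{AB13}.

For general convex sets there is no exact formula for the sum of the volumes. We instead halve the number of excess terms repeatedly, losing a polynomial factor each time.

\subsection{Organization}

Section~\ref{sec:prelim} defines barriers and gives the two examples we need. Section~\ref{sec:cb} proves the Cauchy--Binet lemma. Section~\ref{sec:build} builds sparsifiers for an arbitrary barrier and deduces the main theorems. Section~\ref{sec:apps} contains the applications and the lower bounds.

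\section{Preliminaries}\label{sec:prelim}

We write $e_i$ for the standard basis vectors of $\R^m$, $\one_I$ for the indicator vector of $I\subseteq[m]$, and $\one=\one_{[m]}$. Logarithms are natural unless a base is shown.

\subsection{Barriers}

\begin{definition}\label{def:barrier}
Let $\nu\ge1$ be an integer. A continuous function $\Phi:\R^m\to\R_{\ge0}$ is a \emph{barrier of degree $\nu$} if:
\begin{enumerate}
\item $\Phi(\one)>0$, and $\Phi(tw)=t^\nu\Phi(w)$ for all $w\in\R^m$ and $t\ge0$.
\item $\Phi$ is log-concave.
\item $\Phi$ is nondecreasing and convex in each variable separately.
\end{enumerate}
We write $\Omega=\{\Phi>0\}$ and $\psi=\log\Phi$. We write $w\preceq w'$ if $w'-w\in\overline\Omega$.
\end{definition}

The set $\Omega$ is open, convex and invariant under positive scaling, so $\preceq$ is transitive. If $w\ge0$ coordinatewise, then $w+t\one\in\Omega$ for all $t>0$. Hence coordinatewise inequality implies $\preceq$.

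\begin{lemma}\label{lem:basic}
Let $\Phi$ be a barrier of degree $\nu$.
\begin{enumerate}
\item $\Phi$ is continuously differentiable on $\Omega$. There, $\partial_i\Phi\ge0$ and $\sum_iw_i\,\partial_i\Phi(w)=\nu\,\Phi(w)$.
\item For $w\in\Omega$ and $t\in\R$, we have $\Phi(w+te_i)\ge\Phi(w)+t\,\partial_i\Phi(w)$.
\item For $w,w'\in\Omega$, we have $\psi(w+w')\ge\psi(w)$.
\item Suppose $\lambda\ge0$ has support $I$ and $\Phi(\lambda)>0$. Then $\Phi_\lambda(w)=\Phi\big(\sum_{i\in I}\lambda_iw_ie_i\big)$ is a barrier of degree $\nu$ on $\R^I$. If $w\preceq w'$ for $\Phi_\lambda$, then $\sum_{i\in I}\lambda_iw_ie_i\preceq\sum_{i\in I}\lambda_iw_i'e_i$ for $\Phi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a point of $\Omega$ and a coordinate direction. Convexity of $\Phi$ shows that the left derivative is at most the right derivative. Concavity of $\psi$ gives the reverse inequality. So all partial derivatives exist. A finite concave function with this property on an open convex set is continuously differentiable \cite[Theorem 25.2 and Corollary 25.5.1]{Roc70}. Monotonicity and Euler's identity complete item 1. Item 2 is the tangent line inequality.

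For item 3, concavity and homogeneity give, for $0<s<1$,
\[
\psi(w+w')\ge(1-s)\big(\psi(w)-\nu\log(1-s)\big)+s\big(\psi(w')-\nu\log s\big).
\]
Let $s\to0$. Item 4 is immediate from the definitions.
\end{proof}

\subsection{The Barrier of a Minkowski Sum}

For compact convex sets $A,B\subseteq\R^n$, let $A\ominus B=\{z:z+B\subseteq A\}$. The empty set has volume zero. We use the following result, which rests on a derivative formula of Bol and Matheron.

\begin{fact}[{\cite[Section 2.3]{BBC26}}]\label{fact:convex}
For nonempty compact convex sets $A,B\subseteq\R^n$, the function $t\mapsto\Vol_n(A\ominus tB)$ is convex on $[0,\infty)$.
\end{fact}

Let $C_1,\dots,C_m\subseteq\R^n$ be compact convex sets that contain the origin and whose sum has dimension $n$. Let $h_i(u)=\max_{x\in C_i}\langle x,u\rangle\ge0$, and define
\[
Z(w)=\Big\{z\in\R^n:\ \langle z,u\rangle\le\sum_iw_ih_i(u)\text{ for all }u\in\R^n\Big\},\qquad\Phi(w)=\Vol_n(Z(w)).
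\]
Each $Z(w)$ is compact and convex. For $w\ge0$ we have $Z(w)=\sum_iw_iC_i$.

\begin{lemma}\label{lem:wulff}
This $\Phi$ is a barrier of degree $n$. If $w,w'\ge0$ and $w\preceq w'$, then $\sum_iw_i'C_i$ contains a translate of $\sum_iw_iC_i$. If the sets $C_i$ are symmetric, no translation is needed.
\end{lemma}

\begin{proof}
Homogeneity, monotonicity and $\Phi(\one)>0$ are clear. For $0\le s\le1$ we have
\[
Z((1-s)w+sw')\supseteq(1-s)Z(w)+sZ(w'),
\]
so the Brunn--Minkowski inequality gives log-concavity. For $t\ge0$ we have $Z(w-te_i)=Z(w)\ominus tC_i$. As $w$ is arbitrary, Fact~\ref{fact:convex} shows that $\Phi$ is convex in each variable. A finite separately convex function is continuous \cite[Theorem 2.31]{Dac08}.

By compactness, the set $\{w:Z(w)\neq\emptyset\}$ is closed, so it contains $\overline\Omega$. If $w\preceq w'$, pick $z\in Z(w'-w)$. Comparing support functions gives $z+\sum_iw_iC_i\subseteq\sum_iw_i'C_i$. In the symmetric case $Z(w'-w)$ is symmetric and convex, so we can take $z=0$.
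\end{proof}

\subsection{The Barrier of a Convex Cone}

Let $F$ be a $\nu$-logarithmically homogeneous self-concordant barrier for a proper cone $K$. We need only the following standard properties \cite[Section 2.3]{NN94}. The function $F$ is convex and twice differentiable on $\operatorname{int}K$, and it tends to $+\infty$ at the boundary. It satisfies $F(tx)=F(x)-\nu\log t$ for $t>0$. Finally, for $x\in\operatorname{int}K$ and $h\in K$,
\begin{equation}\label{eq:sc}
F''(x)[h,h]^{1/2}\le-F'(x)[h].
\end{equation}

\begin{lemma}\label{lem:sc}
Let $v_1,\dots,v_m\in K$ have their sum in $\operatorname{int}K$, and put $c=\lceil\nu\rceil/\nu$. Define $\Phi(w)=\exp(-cF(\sum_iw_iv_i))$ if $\sum_iw_iv_i\in\operatorname{int}K$, and $\Phi(w)=0$ otherwise. Then $\Phi$ is a barrier of degree $\lceil\nu\rceil$, and $w\preceq w'$ implies $\sum_iw_iv_i\preceq_K\sum_iw_i'v_i$.
\end{lemma}

\begin{proof}
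Everything except condition 3 of Definition~\ref{def:barrier} is immediate. On $\Omega$, inequality \eqref{eq:sc} and $c\ge1$ give
\[
\partial_i\Phi=-cF'[v_i]\,\Phi\ge0,\qquad\partial_i^2\Phi=\big(c^2F'[v_i]^2-cF''[v_i,v_i]\big)\Phi\ge0 .
\]
Since $v_i\in K$, a line in direction $e_i$ meets $\Omega$ in the empty set, the whole line, or a half-line $(t_0,\infty)$. In the last case $\Phi$ is continuous, zero up to $t_0$, and nondecreasing and convex afterwards. It is therefore convex on the whole line.
\end{proof}

\section{A Cauchy--Binet Lemma}\label{sec:cb}

Fix a barrier $\Phi$ of degree $\nu$ on $\R^m$ and an integer $k\ge1$. For $I\subseteq[m]$, define
\[
g_I(\gamma)=\Phi(\one_I-\gamma\one),\qquad M(I)=\int_0^1k\gamma^{k-1}g_I(\gamma)\,d\gamma .
\]
The function $g_I$ is continuous and nonincreasing, and $g_I(1)\le\Phi(0)=0$. Let $\gamma_I\in[0,1]$ be its smallest nonnegative zero. Then
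\begin{equation}\label{eq:upper}
M(I)\le\gamma_I^k\,\Phi(\one_I).
\end{equation}
Also, $g_{[m]}(\gamma)=(1-\gamma)^\nu\Phi(\one)$ on $[0,1]$, so the beta integral gives
\begin{equation}\label{eq:beta}
M([m])=\Phi(\one)\Big/\binom{\nu+k}{k}.
\end{equation}

\begin{lemma}\label{lem:cb}
If $|I|\ge\nu+k$, then
\[
M(I)\le\sum_{J\subseteq I,\ |J|=\nu+k}M(J).
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:step}
\sum_{i\in I}M(I\setminus\{i\})\ge(|I|-\nu-k)\,M(I).
\end{equation}
If $\gamma_I=0$, then $M(I)=0$ and there is nothing to prove. Otherwise, take $0\le\gamma<\gamma_I$ and put $w=\one_I-\gamma\one\in\Omega$. Since $g_I'(\gamma)=-\sum_{i=1}^m\partial_i\Phi(w)$, Euler's identity reads
\[
\nu\,g_I(\gamma)=\sum_{i\in I}\partial_i\Phi(w)+\gamma\,g_I'(\gamma).
\]
Lemma~\ref{lem:basic}(2) with $t=-1$ gives $g_{I\setminus\{i\}}(\gamma)\ge g_I(\gamma)-\partial_i\Phi(w)$ for each $i\in I$. Summing over $i\in I$,
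\[
\sum_{i\in I}g_{I\setminus\{i\}}(\gamma)\ge(|I|-\nu)\,g_I(\gamma)+\gamma\,g_I'(\gamma).
\]
Multiply by $k\gamma^{k-1}$ and integrate over $[0,\gamma_I)$. The left side becomes at most $\sum_{i\in I}M(I\setminus\{i\})$, because its integrands are nonnegative on all of $[0,1]$. Since $g_I(\gamma_I)=0$, integration by parts gives
\[
\int_0^{\gamma_I}k\gamma^kg_I'(\gamma)\,d\gamma=-k\,M(I).
\]
This proves \eqref{eq:step}.

We now induct on $|I|$. The case $|I|=\nu+k$ is trivial. For larger $I$, apply the induction hypothesis to each $I\setminus\{i\}$ in \eqref{eq:step}. Every $J\subseteq I$ of size $\nu+k$ appears exactly $|I|-\nu-k$ times. Dividing by this number finishes the proof.
\end{proof}

\begin{proposition}[Selecting $\nu+k$ Terms]\label{prop:select}
Suppose $m\ge\nu+k$, and let
\[
\Gamma=\bigg(\binom{\nu+k}{k}\sum_{|J|=\nu+k}\frac{\Phi(\one_J)}{\Phi(\one)}\bigg)^{1/k}.
\]
There is a set $J$ of size $\nu+k$ with $\Phi(\one_J)>0$ and $\one\preceq\Gamma\,\one_J\preceq\Gamma\,\one$.
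\end{proposition}

\begin{proof}
By \eqref{eq:beta}, Lemma~\ref{lem:cb} and \eqref{eq:upper},
\[
\Phi(\one)\Big/\binom{\nu+k}{k}\le\sum_{|J|=\nu+k}\gamma_J^k\,\Phi(\one_J).
\]
The left side is positive. Hence $\Gamma>0$, and some $J$ with $\Phi(\one_J)>0$ has $\gamma_J\ge1/\Gamma$. The vector $\one_J-\gamma\one$ lies in $\Omega$ for $0\le\gamma<\gamma_J$, so $\one_J-\one/\Gamma\in\overline\Omega$. This is the first inequality. The second holds coordinatewise.
\end{proof}

\section{Building the Sparsifiers}\label{sec:build}

Given a barrier $\Phi$, we call $\lambda\in\R^m_{\ge0}$ a \emph{$\kappa$-sparsifier} if $\Phi(\lambda)>0$ and $\one\preceq\lambda\preceq\kappa\one$. Its \emph{size} is the number of its nonzero entries. Sparsifiers compose, by Lemma~\ref{lem:basic}(4): if $\lambda$ is a $\kappa$-sparsifier for $\Phi$ and $\mu$ is a $\kappa'$-sparsifier for $\Phi_\lambda$, then the vector $(\lambda_i\mu_i)_i$, extended by zeros, is a $\kappa\kappa'$-sparsifier for $\Phi$.

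\subsection{The Greedy Procedure}

The following argument maintains an upper and a lower barrier, as in \cite{BSS12}. Letting an optimization problem choose their positions follows the regularization viewpoint of \cite{ALO15}.

\begin{lemma}\label{lem:greedy}
Let $\Phi$ be a barrier of degree $\nu$, and let $N=d\nu$ be an integer with $d\ge16$. Then $\Phi$ has a $\big(1+\frac5{\sqrt d-3.2}\big)$-sparsifier of size at most $N$.
\end{lemma}

\begin{proof}
Rescale so that $\Phi(\one)=1$. For $a\in\R^m_{\ge0}$, define
\[
P^+(a)=\min_{u}\big\{u-\psi(u\one-a)\big\},\qquad P^-(a)=\max_{\ell}\big\{\ell+\psi(a-\ell\one)\big\},
\]
where the arguments of $\psi$ are required to lie in $\Omega$.

Both optima are attained. The admissible values of $u$ form an open half-line $(u_0,\infty)$ with $u_0\ge0$. The objective tends to $+\infty$ at $u_0$ by continuity of $\Phi$, and at $\infty$ because $\psi(u\one-a)\le\nu\log u$. The same reasoning applies to $\ell$, using $\psi(a-\ell\one)\le\nu\log(\|a\|_\infty-\ell)$. At $a=0$ we have
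\[
P^+(0)=\nu-\nu\log\nu,\qquad P^-(0)=-\nu+\nu\log\nu .
\]

\emph{One step.} Let $\theta=d^{-1/2}$. Given $a$, let $u$ and $\ell$ be the optimizers, and put $U=u\one-a$ and $L=a-\ell\one$. The first-order conditions say that the nonnegative vectors $p=\nabla\psi(U)$ and $q=\nabla\psi(L)$ each have coordinate sum $1$. Hence some index $i$ has $q_i>0$ and $p_i\le q_i$. Put $t=\theta/q_i$. By Lemma~\ref{lem:basic}(2),
\[
\Phi(U-te_i)\ge(1-\theta)\,\Phi(U),\qquad\Phi(L+te_i)\ge(1+\theta)\,\Phi(L).
\]
Testing the two optimization problems at the old values $u$ and $\ell$, we get
\[
P^+(a+te_i)\le P^+(a)-\log(1-\theta),\qquad P^-(a+te_i)\ge P^-(a)+\log(1+\theta).
\]

\emph{After $N$ steps.} Start at $a=0$ and take $N$ such steps. The final vector $a$ has at most $N$ nonzero entries. Its optimizers satisfy
\begin{align}
u-\psi(U)&\le\nu-\nu\log\nu-N\log(1-\theta),\label{eq:up}\\
\ell+\psi(L)&\ge-\nu+\nu\log\nu+N\log(1+\theta).\label{eq:low}
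\end{align}
Put $G=u-\ell$. Then $U+L=G\one\in\Omega$, so $G>0$. Concavity gives $\psi(U)+\psi(L)\le2\nu\log(G/2)$. Subtract \eqref{eq:low} from \eqref{eq:up}, divide by $2\nu$, and write $y=G/(2\nu)$. This gives
\[
y-1-\log y\le-\frac d2\log\Big(1-\frac1d\Big)\le\frac{d}{2(d-1)}\le\frac8{15}.
\]
The left side is increasing for $y\ge1$ and exceeds $0.58$ at $y=2.5$. Therefore $G\le5\nu$.

By Lemma~\ref{lem:basic}(3), $\psi(L)\le\psi(G\one)\le\nu\log(5\nu)$. Also, $N\log(1+\theta)\ge N(\theta-\theta^2/2)=\nu(\sqrt d-1/2)$. Substituting both bounds into \eqref{eq:low},
\[
\ell\ge\nu\big(\sqrt d-\tfrac32-\log5\big)\ge\nu\big(\sqrt d-3.2\big)>0 .
\]
We have $\ell\one\preceq a\preceq u\one$ and $\Phi(a)\ge\Phi(L)>0$. So $a/\ell$ is a $\kappa$-sparsifier with $\kappa=u/\ell=1+G/\ell$, which is at most the stated value.
\end{proof}

Taking $d=36$ shows that every barrier has a $3$-sparsifier of size at most $36\nu$.

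\subsection{Removing the Excess Terms}

\begin{theorem}\label{thm:barrier}
For every integer $N>\nu$, every barrier of degree $\nu$ has a $\kappa(\nu,N)$-sparsifier of size at most $N$.
\end{theorem}

\begin{proof}
The case $N\ge16\nu$ is Lemma~\ref{lem:greedy}. Otherwise, let $k=\min\{N-\nu,\nu\}$. Put $k_j=2^jk$ and $T=\lceil\log_2(35\nu/k)\rceil$, so that $T\le\log_2(70\nu/k)$. We start with a $3$-sparsifier of size at most $36\nu\le\nu+k_T$.

For $j=T-1,\dots,0$, we reduce the size from at most $\nu+2k_j$ to at most $\nu+k_j$. Let $\lambda$ be the current sparsifier, and let $s\le36\nu$ be its size. If $s\le\nu+k_j$, we do nothing. Otherwise, we apply Proposition~\ref{prop:select} to $\Phi_\lambda$ with parameter $k_j$.

By monotonicity, each ratio in the definition of $\Gamma$ is at most $1$. Moreover, $1\le s-\nu-k_j\le k_j\le s$. Recall that $\binom sr\le(es/r)^r$, and that this bound increases with $r$ on $(0,s]$. Hence
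\[
\Gamma^{k_j}\le\binom{\nu+k_j}{k_j}\binom{s}{s-\nu-k_j}\le\Big(\frac{es}{k_j}\Big)^{2k_j}.
\]
So $\Gamma\le(36e\nu/k)^2\le(100\nu/k)^2$. Composing the $T$ rounds gives a sparsifier of size at most $\nu+k\le N$, with factor at most $3(100\nu/k)^{2T}\le\kappa(\nu,N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mink}]
Translate each $C_i$ so that it contains the origin; symmetric sets need no translation. Work in the $n$-dimensional span of $C$, and combine Lemma~\ref{lem:wulff} with Theorem~\ref{thm:barrier}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Combine Lemma~\ref{lem:sc} with Theorem~\ref{thm:barrier}.
\end{proof}

\subsection{The Polynomial Bound for $\ell_1$ Norms}

For zonotopes we can compute $\Gamma$ exactly, so a single round suffices. The next statement involves no reweighting.

\begin{proposition}\label{prop:rows}
Let $A\in\R^{m\times n}$ have rank $n$, and let $1\le k\le m-n$. There is a set $J$ of $n+k$ rows such that the submatrix $A_J$ satisfies, for every $x\in\R^n$,
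\[
\|A_Jx\|_1\ge\frac{k^2}{e^2(n+k)(m-n)}\,\|Ax\|_1 .
\]
\end{proposition}

\begin{proof}
Let $a_1,\dots,a_m$ be the rows of $A$. Let $\Phi$ be the barrier of the segments $C_i=[-a_i,a_i]$, whose support functions are $x\mapsto|\langle a_i,x\rangle|$. The volume formula for zonotopes \cite{She74} states that
\[
\Phi(\one_J)=2^n\sum_{B\subseteq J,\ |B|=n}|\det A_B| .
\]
Each set $B$ of size $n$ lies in exactly $\binom{m-n}{k}$ sets $J$ of size $n+k$. Therefore
\[
\Gamma=\bigg(\binom{n+k}{k}\binom{m-n}{k}\bigg)^{1/k}\le\frac{e^2(n+k)(m-n)}{k^2}.
\]
Proposition~\ref{prop:select} and Lemma~\ref{lem:wulff} give a set $J$ with $\sum_{i=1}^mC_i\subseteq\Gamma\sum_{i\in J}C_i$. Comparing support functions completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
First suppose that $A$ has rank $n$. Theorem~\ref{thm:mink} with $N=36n$ gives a matrix $A'$, made of $s\le36n$ rescaled rows of $A$, such that
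\[
\|Ax\|_1\le\|A'x\|_1\le3\|Ax\|_1\quad\text{for all }x.
\]
If $s\le n+k$, we are done. Otherwise, apply Proposition~\ref{prop:rows} to $A'$, and multiply the selected rows by $e^2(n+k)(s-n)/k^2\le70e^2(n/k)^2$. The resulting approximation factor is at most $210e^2(n/k)^2<1552(n/k)^2$.

If $A$ has rank $r$ with $0<r<n$, apply this argument in the row space of $A$, with $r$ in place of $n$ and $\min\{k,r\}$ in place of $k$. Neither the size bound nor the factor increases. The case $A=0$ is trivial.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Subspaces of $L_1$}

\begin{proof}[Proof of Corollary~\ref{cor:L1}]
Approximate a basis of the subspace by simple functions. This shows that the subspace is $1.01$-isomorphic to a subspace of $\ell_1^m$ for some finite $m$. Its norm is then $x\mapsto\|Ax\|_1$ for a matrix $A$ of rank $n$. The proof of Theorem~\ref{thm:l1} embeds it into $\ell_1^{n+k}$ with distortion at most $1552(n/k)^2$, and $1.01\cdot1552<1600$. The last assertion follows from the classical isometric embedding of $L_p$ into $L_1$ for $1\le p\le2$.
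\end{proof}

\subsection{Seminorms and Hypergraph Cuts}

\begin{proof}[Proof of Corollary~\ref{cor:semi}]
Each seminorm $f_i$ is the support function of a symmetric compact convex set $C_i$ \cite[Theorem 1.7.1]{Sch14}. If $\sum_iC_i$ has dimension $n$, apply Theorem~\ref{thm:mink} and compare support functions.

Suppose instead that its span $E$ has dimension $r<n$; we may assume $r\geq1$. Let $\Phi$ be the barrier of degree $r$ given by Lemma~\ref{lem:wulff} in $E$. Since $n/r\ge1$, the function $\Phi^{n/r}$ is a barrier of degree $n$ with the same order $\preceq$. Apply Theorem~\ref{thm:barrier} to it.

For hypergraphs, we use the reduction from \cite{BBC26}. A hyperedge $e$ of weight $w_e$ gives the seminorm $f_e(x)=w_e\max_{u,v\in e}|x_u-x_v|$. The sum $\sum_ef_e(\one_S)$ is the weight of the cut $S$.
\end{proof}

\subsection{Lower Bounds}\label{sec:lower}

We close with two elementary examples showing that the loss must grow polynomially in $n/k$. The second is standard.

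\begin{proposition}
Let $1\le k<n$.
\begin{enumerate}
\item There is a sum of absolute values of linear forms on $\R^n$ for which every reweighted sub-sum with at most $n+k$ terms has approximation factor at least $n/(2k+2)$.
\item Every linear embedding of $\ell_2^n$ into $\ell_1^{n+k}$ has distortion at least $\sqrt{n/(k+1)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For item 1, let $b=\lfloor n/(k+1)\rfloor+1$. Take $k+1$ disjoint copies of the complete graph on $b$ vertices. Consider the sum of $|x_u-x_v|$ over all edges, with $x$ taken modulo constants on each copy. This uses $(k+1)(b-1)\le n$ dimensions. For each remaining dimension, add the absolute value of a new coordinate.

A sub-sum with a finite approximation factor keeps all the extra terms and a connected spanning subgraph of each copy. If it has at most $n+k$ terms, it keeps only a spanning tree in some copy. Scale the weights so that the sub-sum dominates the original sum.

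Let $v$ be a centroid of that tree. Deleting $v$ leaves components of sizes $s_j\le b/2$ with $\sum_js_j=b-1$. The cut around the $j$th component has original value $s_j(b-s_j)$ and contains one tree edge. That edge therefore has weight at least $s_jb/2$. Hence the cut $\{v\}$ has value at least $(b-1)b/2$ in the sub-sum, while its original value is $b-1$. The approximation factor is at least $b/2\ge n/(2k+2)$.

For item 2, the image of the embedding has codimension $k$. It thus contains a nonzero vector supported on any given $k+1$ coordinates. Using disjoint blocks of coordinates, it contains an isometric copy of $\ell_1^t$ with $t=\lfloor(n+k)/(k+1)\rfloor\ge n/(k+1)$. The Banach--Mazur distance between $\ell_1^t$ and $\ell_2^t$ is $\sqrt t$.
\end{proof}

\end{document}
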